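# Fully commutative Kazhdan–Lusztig cells in arbitrary Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all Coxeter groups in which the fully commutative elements form a union of Kazhdan–Lusztig cells. We compute Lusztig's $a$-function on every fully commutative element, and we show that the two-sided cells of an irreducible Coxeter group that is neither finite nor affine are the level sets of $a$. We also disprove the conjectured projection property for generalized Temperley–Lieb algebras.

## Introduction

Let $W$ be a Coxeter group with graph $X$, and let $W_c$ be its set of fully commutative elements [24]. Green and Losonczy [13] asked when $W_c$ is a union of Kazhdan–Lusztig cells, and related the question to the Temperley–Lieb quotient of the Hecke algebra. For finite irreducible $W$ they showed that the only obstruction is a subgraph of type $D_4$. Shi [20, 21] extended this to affine groups, where $\widetilde B_3$ and $\widetilde F_4$ are also obstructions. We know of no classification beyond these cases.

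In this paper we answer the question for every Coxeter graph. Let $n(X)$ be the largest number of pairwise commuting generators, and let $m(X)\ge 3$ be the smallest label on an edge of $X$. Our main result, Theorem 3.1.1, states that for connected $X$ the set $W_c$ is a union of cells if and only if

$$n(X)<m(X),\quad\text{or}\quad X\text{ is of type }A_r,\ B_r,\ \widetilde A_r\text{ or }\widetilde C_r .$$

Sufficiency of the inequality comes from Theorem 2.2.1, which says that the $a$-value of a fully commutative element equals its width. Shi [22] proved that equality for Weyl and affine Weyl groups; see also [14]. Necessity comes from comparing cells in groups that are neither finite nor affine. There we determine the whole two-sided preorder: $x\le_{LR}y$ if and only if $a(x)\ge a(y)$ (Theorem 3.1.2). This identifies the fully commutative cells even when $W_c$ is not a union of cells.

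Our tools are Soergel bimodules [23, 6] and a Zariski density theorem of Benoist and de la Harpe [1]. We attach an ideal of polynomials to each two-sided cell. In type $A$, an ideal of this kind appears in Elias's categorification of the Temperley–Lieb algebra [4], and the polynomials of §3.3 are those that generate Macdonald's representations [18]. Theorem 3.1.2 also uses the hard Lefschetz theorems of [7] and [25], but Theorem 3.1.1 does not. Boundedness of $a$, proved by Chen and Hu [2], is used only in Corollary 3.1.4.

In §4 we give a fully commutative element whose Kazhdan–Lusztig basis element does not project to the canonical basis of the Temperley–Lieb quotient.

## 1. Kazhdan–Lusztig bases and cells

### 1.1 Kazhdan–Lusztig bases

Let $X$ be a Coxeter graph with finite vertex set $S$, let $W=W(X)$, and let $m(s,t)$ be the order of $st$. Write $D_L(w)$ and $D_R(w)$ for the descent sets of $w$. A product is *reduced* if the lengths of its factors add. If $J\subseteq S$ generates a finite group $W_J$, its longest element is $w_J$. A subset of $S$ is *commuting* if its elements commute pairwise.

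We follow the notation of [13]. Let $\mathcal A=\mathbb Z[v,v^{-1}]$ and $\mathcal A^-=\mathbb Z[v^{-1}]$. The Hecke algebra $\mathcal H$ has standard basis $\{\widetilde T_w\}$, with $\widetilde T_s^2=1+(v-v^{-1})\widetilde T_s$. Its Kazhdan–Lusztig basis consists of the bar-invariant elements
$$C'_w=\sum_{x\le w}\widetilde P_{x,w}\widetilde T_x ,$$
where $\widetilde P_{w,w}=1$ and $0\ne\widetilde P_{x,w}\in v^{-1}\mathcal A^-$ for $x<w$. Write $C'_xC'_y=\sum_z h_{x,y,z}C'_z$. The $h_{x,y,z}$ are bar-invariant.

The preorders $\le_L,\le_R,\le_{LR}$ and their cells are those of [15], so the identity $e$ is the greatest element. We use the following facts from [15], together with their left–right mirror images.

- **(K1)** If $sx>x$, then $C'_sC'_x=C'_{sx}+\sum\mu(z,x)C'_z$, summed over $z<x$ with $sz<z$. Here $\mu(z,x)\in\mathbb Z$, and $\mu(z,x)=1$ if $\ell(z)=\ell(x)-1$.
- **(K2)** If $C'_z$ occurs in $C'_xC'_y$, in particular if $z=xy$ is reduced, then $z\le_Rx$ and $z\le_Ly$. If $z\le_Rx$, then $D_L(x)\subseteq D_L(z)$.
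- **(K3)** If $s\in D_L(w)$ and $sx>x$, then $\widetilde P_{x,w}=v^{-1}\widetilde P_{sx,w}$.

**Theorem 1.1.1 (Elias–Williamson [6]).** *All $\widetilde P_{x,w}$ and $h_{x,y,z}$ have nonnegative coefficients.*

### 1.2 The $a$-function

Put $a(z)=\sup_{x,y}\deg h_{x,y,z}$ and $\Delta(z)=-\deg\widetilde P_{e,z}$. The next lemma is standard [16, 17]. We include its proof to show that no boundedness hypothesis is needed.

**Lemma 1.2.1.**

(i) *We have $\deg h_{x,y,z}\le\Delta(z)$, and equality forces $y=x^{-1}$.*

(ii) *For each $x$ there is exactly one element $d=d(x)$ with $\deg h_{x,x^{-1},d}=\Delta(d)$. Both $h_{x,x^{-1},d}$ and $\widetilde P_{e,d}$ have leading coefficient $1$.*

(iii) *If $z'\le_{LR}z$, then $a(z')\ge a(z)$.*

(iv) *If $W_J$ is finite, then $a(w_J)=\ell(w_J)$.*

*Proof.* The coefficient of $\widetilde T_e$ in $C'_xC'_y$ is
$$\sum_z h_{x,y,z}\widetilde P_{e,z}=\sum_u\widetilde P_{u,x}\widetilde P_{u^{-1},y}\in\delta_{xy,e}+v^{-1}\mathcal A^- .$$
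By positivity there is no cancellation on the left, which gives (i) and (ii). Part (iv) holds because $\deg h_{w_J,w_J,w_J}=\ell(w_J)=\Delta(w_J)$.

Since $a(z)=a(z^{-1})$, it is enough to prove (iii) when $sz>z$ and $C'_{z'}$ occurs in $C'_sC'_z$. Choose $x,y$ with $\deg h_{x,y,z}=a(z)$. By (K2) we have $sx>x$, so $C'_sC'_x$ is an integer combination of basis elements $C'_{x'}$. By positivity, the coefficient of $C'_{z'}$ in $C'_sC'_xC'_y$ has degree at least $a(z)$. The same is therefore true of some $h_{x',y,z'}$. ∎

### 1.3 Soergel bimodules

Let $\mathfrak h$ be the real realization of $W$ used in [6, 7, 25]. It has linearly independent roots $\alpha_s\in\mathfrak h^*$ and linearly independent coroots $\alpha_s^\vee\in\mathfrak h$, with $\langle\alpha_s,\alpha_t^\vee\rangle=-2\cos(\pi/m(s,t))$, and $W$ acts faithfully on it. Let $R=\operatorname{Sym}\mathfrak h^*$. The space $R_j$ of homogeneous polynomials of degree $j$ is placed in degree $2j$.

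Soergel bimodules form a Krull–Schmidt monoidal category of graded $R$-bimodules. Its indecomposable objects are the shifts $B_x(j)$ of bimodules $B_x$, $x\in W$. We write $MM'$ for $M\otimes_RM'$, and $\operatorname{Hom}$ for maps of degree zero. The following facts are in [23, 6]; see also [5].

- **(S1)** The split Grothendieck ring is $\mathcal H$, with $B_x(j)$ corresponding to $v^jC'_x$.
- **(S2)** $\operatorname{Hom}(B_x,B_x(j))$ is $0$ for $j<0$ and $\mathbb R$ for $j=0$.
- **(S3)** The $R$-modules $\bigoplus_j\operatorname{Hom}(R,B_z(j))$ and $\bigoplus_j\operatorname{Hom}(B_z,R(j))$ are free of graded rank $\widetilde P_{e,z}(v^{-1})$. In particular, their lowest degree is $\Delta(z)$.
- **(S4)** If $W_J$ is finite, with ring of invariants $R^J$, then $B_{w_J}\cong R\otimes_{R^J}R\,(\ell(w_J))$.

For $f\in R$, let $\widehat f$ be the endomorphism $b\otimes b'\mapsto bf\otimes b'$ of a product $MM'$. Put $\partial_sf=(f-sf)/\alpha_s$. There are degree zero maps $\eta_s:R\to B_sB_s$ and $\varepsilon_s:B_sB_s\to R$, given by
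$$\eta_s(1)=\tfrac12(\alpha_s\otimes1\otimes1+1\otimes1\otimes\alpha_s),\qquad \varepsilon_s(g\otimes f\otimes g')=g\,\partial_s(f)\,g' .$$
They make $B_s$ its own dual in the monoidal sense, and they satisfy
$$\varepsilon_s\widehat f\eta_s(1)=f-sf. \tag{1}$$
Thus $B_{s_1}\cdots B_{s_r}$ is dual to $B_{s_r}\cdots B_{s_1}$. Comparing top summands for a reduced expression shows that $B_x$ is dual to $B_{x^{-1}}$.

Let $d=d(x)$ and $k=\Delta(d)$. By Lemma 1.2.1 (ii), each of $B_d(k)$ and $B_d(-k)$ occurs exactly once in $B_xB_{x^{-1}}$. Fix a decomposition into indecomposables, and let $\iota:B_d(k)\to B_xB_{x^{-1}}$ and $\pi:B_xB_{x^{-1}}\to B_d(-k)$ be the resulting inclusion and projection. Choose nonzero maps $\eta':R\to B_d(k)$ and $\varepsilon':B_d(-k)\to R$.

**Lemma 1.3.1.** *The spaces $\operatorname{Hom}(R,B_xB_y(j))$ and $\operatorname{Hom}(B_xB_y,R(j))$ vanish if $j<0$, and also if $j=0$ and $y\ne x^{-1}$. If $j=0$ and $y=x^{-1}$, they are spanned by $\eta_x=\iota\eta'$ and $\varepsilon_x=\varepsilon'\pi$, respectively.*

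*Proof.* Decompose $B_xB_y$ using (S1), and apply (S3) and Lemma 1.2.1 (i), (ii) to each summand. ∎

The use of duality in the next proof follows Mazorchuk and Miemietz [19].

**Proposition 1.3.2.**

(i) *We have $x\sim_Rd(x)$ and $a(x)=\Delta(d(x))$.*

(ii) *If $x\le_{LR}y$, there exists $z$ with $z\sim_Rx$ and $z\le_Ly$.*

*Proof.* Let $d=d(x)$. By duality, the identity of $B_x$ factors through the map $B_x\to B_xB_{x^{-1}}B_x$ induced by the coevaluation. The coevaluation is a multiple of $\eta_x$, so $B_x$ is a summand of a shift of $B_dB_x$. Hence $C'_x$ occurs in $C'_dC'_x$, and $x\le_Rd$. Also $d\le_Rx$, by (K2). Lemma 1.2.1 now gives $a(x)=a(d)=\Delta(d)$.

If $x\le_{LR}y$, then by positivity $C'_x$ occurs in some $C'_uC'_yC'_{u'}$, and hence in $C'_dC'_uC'_yC'_{u'}$. So it occurs in $C'_zC'_{u'}$ for some $C'_z$ occurring in $C'_dC'_uC'_y$. Then $x\le_Rz\le_Rd\sim_Rx$ and $z\le_Ly$. ∎

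## 2. Fully commutative elements

### 2.1 Compatibility with cells

Call $w_{\{s,t\}}$ a *braid element* if $3\le m(s,t)<\infty$. An element is fully commutative if and only if it is not a reduced product $xwy$ with $w$ a braid element [24]. In particular, the descent sets of a fully commutative element are commuting.

Let $\mathcal J$ be the ideal of $\mathcal H$ generated by the $C'_w$ with $w$ a braid element. Let $\theta:\mathcal H\to\mathcal{TL}=\mathcal H/\mathcal J$ be the quotient map. The elements $\widetilde t_w=\theta(\widetilde T_w)$ with $w\in W_c$ form a basis of $\mathcal{TL}$ [8].

**Theorem 2.1.1 (Green–Losonczy [13, Theorem 2.2.3]).** *The following are equivalent:*

(i) *$\mathcal J$ is spanned by a subset of the Kazhdan–Lusztig basis;*

(ii) *$\theta(C'_w)=0$ for every $w\notin W_c$;*

(iii) *$x\le_{LR}w$ and $w\notin W_c$ imply $x\notin W_c$.*

We call $X$ *compatible* if these conditions hold. Apparently weaker conditions turn out to be enough. For finite and affine groups, the equivalence of (i) and (iii) below is due to Shi [21].

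**Proposition 2.1.2.** *If $x\le_{LR}w$ for a braid element $w$, then neither the left cell nor the right cell of $x$ is contained in $W_c$. Moreover, the following are equivalent:*

(i) *$X$ is compatible;*

(ii) *no $x\in W_c$ satisfies $x\le_{LR}w$ for a braid element $w$;*

(iii) *$W_c$ is a union of two-sided cells;*

(iv) *$W_c$ is a union of left cells.*

*Proof.* Suppose $x\le_{LR}w=w_{\{s,t\}}$. Proposition 1.3.2 (ii) gives $z\sim_Rx$ with $z\le_Lw$. Then $s,t\in D_R(z)$, so $z\notin W_c$. Taking inverses gives the statement for left cells, and (iv) ⇒ (ii) follows.

By (K2), every element outside $W_c$ lies below a braid element in $\le_{LR}$, so (ii) ⇒ (i). The implications (i) ⇒ (iii) ⇒ (iv) are clear. ∎

### 2.2 The $a$-function on $W_c$

The *width* $n(x)$ of $x\in W_c$ is the largest size of a commuting set $A$ for which there is a reduced factorization $x=uw_Au'$.

**Theorem 2.2.1.** *For any Coxeter graph and any $x\in W_c$, we have $a(x)=n(x)$. Moreover, $x\sim_{LR}w_A$ for some commuting set $A$ of size $n(x)$.*

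The proof depends on the following lemma.

**Lemma 2.2.2.** *Let $x\in W_c$, let $A=D_R(x)$, and write $x=yw_A$ as a reduced product. Suppose that no reduced expression for $x$ ends in two noncommuting generators. Then the product $yw_Ay^{-1}$ is reduced.*

*Proof.* Choose reduced words $\mathbf y$ and $\mathbf a$ for $y$ and $w_A$. Let $\mathbf y'$ be the reverse of $\mathbf y$, and let $\mathbf w=\mathbf y\mathbf a\mathbf y'$.

We claim that between an occurrence of $t$ in $\mathbf y$ and an occurrence of $t$ in $\mathbf y'$ there are at least two letters that do not commute with $t$. It is enough to consider the last $t$ in $\mathbf y$ and its mirror image. If a later letter of $\mathbf y$ fails to commute with $t$, then that letter and its mirror image will do. Otherwise $y$ has a reduced expression ending in $t$, and $t\notin A$ because $yw_A$ is reduced. If $t$ commuted with all of $A$, it would lie in $D_R(x)=A$. If it failed to commute with exactly one $s\in A$, then $x$ would have a reduced expression ending in $ts$. So it fails to commute with two letters of $\mathbf a$, and the claim follows.

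Suppose that $\mathbf w$ is not reduced. By Tits' solution of the word problem, commutations turn $\mathbf w$ into a word with a factor $F$ that is either $tt$ or an alternating word in $s,t$ of length $m(s,t)\ge3$. Commutations preserve the relative order of equal letters and of noncommuting letters. Since $\mathbf{ya}$ and $\mathbf{ay}'$ are reduced words for fully commutative elements, $F$ must contain a letter from $\mathbf y$ and a letter from $\mathbf y'$. It contains at most one letter from $\mathbf a$.

It follows that $F$ contains two equal letters, one from $\mathbf y$ and one from $\mathbf y'$, with at most one letter between them. This contradicts the claim. ∎

*Proof of Theorem 2.2.1.* We show by induction on $\ell(x)$ that there is a reduced factorization
$$x=uw_Au',\quad\text{with $A$ commuting,}\quad x\sim_Ruw_A,\quad a(x)\le|A|. \tag{2}$$
If $x$ lies in the same right cell as one of its proper prefixes, then (2) follows from the inductive hypothesis for that prefix. Assume that it does not.

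Suppose that a reduced expression for $x$ ends in $ts$, where $s$ and $t$ do not commute. Then $t\in D_R(xs)$, and $t\notin D_R(x)$ because $D_R(x)$ is commuting. By (K1), $C'_{xs}$ occurs in $C'_xC'_t$. Hence $xs\sim_Rx$, contrary to assumption.

So Lemma 2.2.2 applies, and we use its notation. For $A'\subseteq A$, put $x_{A'}=yw_{A'}$. We have
$$\prod_{s\in A}(\widetilde T_s^2-1)=(v-v^{-1})^{|A|}\widetilde T_{w_A}.$$
Expand the product, and multiply by $\widetilde T_y$ on the left and $\widetilde T_{y^{-1}}$ on the right. This gives
$$\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}\,\widetilde T_{x_{A'}}\widetilde T_{x_{A'}^{-1}}=(v-v^{-1})^{|A|}\,\widetilde T_{yw_Ay^{-1}}. \tag{3}$$

Let $d=d(x)$. For $h\in\mathcal H$, let $\gamma(h)$ be the coefficient of $v^{\Delta(d)}C'_d$ in $h$. Each $\widetilde T_z$ lies in $C'_z+\sum_{z'}v^{-1}\mathcal A^-C'_{z'}$. So Lemma 1.2.1 shows that $\gamma(\widetilde T_z\widetilde T_{z^{-1}})$ is $1$ if $d(z)=d$, and $0$ otherwise.

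If $A'\ne A$, then $x_{A'}$ is a proper prefix of $x$, so $d(x_{A'})\ne d$ by Proposition 1.3.2 (i). Hence $\gamma$ takes the value $1$ on the left side of (3). All Kazhdan–Lusztig coefficients of the right side have degree at most $|A|$. Therefore $a(x)=\Delta(d)\le|A|$, and (2) holds with $u=y$ and $u'=e$.

By (K2) and Lemma 1.2.1 (iii), (iv), we have $n(x)\le a(x)$. Together with (2), this gives $|A|=n(x)=a(x)$.

Finally, put $z=w_Au^{-1}$ and $d'=d(z)$, so that $\Delta(d')=a(z)=|A|$. Since $d'\le_Rw_A$, we have $A\subseteq D_L(d')$. Then (K3) gives $\widetilde P_{e,d'}=v^{-|A|}\widetilde P_{w_A,d'}$, which forces $d'=w_A$. Thus $z\sim_Rw_A$, and $x\sim_Ruw_A\sim_Lw_A$. ∎

## 3. The classification

### 3.1 Statement of results

Recall that $n(X)$ is the largest size of a commuting subset of $S$. The number $m(X)$ is the least value $m(s,t)\ge3$, taken to be $\infty$ if no such value is finite. We call $X$ *indefinite* if it is connected and $W$ is neither finite nor affine.

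**Theorem 3.1.1.** *A Coxeter graph is compatible if and only if each connected component is. A connected graph $X$ is compatible if and only if $n(X)<m(X)$ or $X$ is of type $A_r$, $B_r$, $\widetilde A_r$ or $\widetilde C_r$.*

For example, the star with $r$ edges, all labelled $m$, is compatible if and only if $r<m$. So there are infinitely many minimal incompatible graphs, of which $D_4$ is the smallest. The path with labels $5,3,3,3$ is also incompatible.

**Theorem 3.1.2.** *Let $X$ be indefinite and let $x,y\in W$. Then $x\le_{LR}y$ if and only if $a(x)\ge a(y)$. In particular, the two-sided cells are the nonempty level sets of $a$, and they are totally ordered.*

**Corollary 3.1.3.** *Let $X$ be indefinite. The two-sided cells contained in $W_c$ are exactly the sets*
$$\{x\in W_c:n(x)=k\},\qquad 0\le k\le n(X),\quad k<m(X).$$
*No other two-sided cell contains a left or right cell that lies in $W_c$.*

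*Proof.* Every element outside $W_c$ lies below a braid element, so it has $a$-value at least $m(X)$. The level sets with $k<m(X)$ therefore lie in $W_c$, and Theorem 2.2.1 identifies them. If $a(x)\ge m(X)$, then $x$ lies below a braid element by Theorem 3.1.2, and Proposition 2.1.2 applies. ∎

**Corollary 3.1.4.** *Every Coxeter group of finite rank has finitely many two-sided cells.*

*Proof.* We may assume that $X$ is connected. The affine case is due to Lusztig [16, II]. In the indefinite case, combine Theorem 3.1.2 with the theorem of Chen and Hu [2] that $a$ is bounded in finite rank. ∎

### 3.2 Ideals of polynomials

For $y\in W$, let $\mathcal I_y$ be the class of finite direct sums of shifts of the $B_z$ with $z\le_{LR}y$. By (S1) and (K2), it is closed under direct summands and under tensoring on either side with Soergel bimodules.

Let $K_y$ be the span of those $f\in R_j$, $j\ge0$, for which multiplication by $f$, as a map $R\to R(2j)$, factors through an object of $\mathcal I_y$. This is a homogeneous ideal of $R$.

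**Lemma 3.2.1.** *If $f\in K_y$ is homogeneous, then on any product $MM'$ of Soergel bimodules the map $\widehat f$ factors through an object of $\mathcal I_y$. The ideal $K_y$ is $W$-stable.*

*Proof.* If $f$ factors through $N\in\mathcal I_y$, then $\widehat f$ factors through $MNM'$. Taking $M=M'=B_s$ and using (1), we obtain $f-sf\in K_y$. ∎

For the rest of §3.2, and in §3.3, let $X$ be indefinite. Let $V\subseteq\mathfrak h^*$ be the span of the roots, equipped with the Tits form $(\alpha_s,\alpha_t)=-\cos(\pi/m(s,t))$. This form is not positive semidefinite. Let $E$ be the quotient of $V$ by its radical.

We have $\dim E\ge3$. Indeed, if $m(s,t)<\infty$ for some $s\ne t$, then $V$ contains a positive definite plane as well as a negative vector. Otherwise $|S|\ge3$, and the Gram matrix has the nonzero eigenvalues $2$ and $2-|S|$.

**Theorem 3.2.2 (Benoist–de la Harpe [1]; see also [3]).** *The image of $W$ is Zariski dense in the group of isometries of $V$ that fix the radical pointwise. In particular, its image in $O(E)$ is Zariski dense.*

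Let $Q\in\operatorname{Sym}^2E$ be the invariant element dual to the form, and put $\mathcal O=\operatorname{Sym}E/(Q)$. By the classical theory of harmonic polynomials,
$$\operatorname{Sym}^kE=H_k\oplus Q\operatorname{Sym}^{k-2}E, \tag{4}$$
where $H_k\cong\mathcal O_k$ is an irreducible $O(E)$-module. By Theorem 3.2.2, each $\mathcal O_k$ is therefore an irreducible $W$-module.

**Definition 3.2.3.** Let $x\in W$ and $k=a(x)$. A *test triple* for $x$ consists of an element $\Phi\in\mathbb RW$, a linear form $\lambda$ on $R_k$, and a polynomial $p\in K_x\cap\operatorname{Sym}^kV$, such that:

(a) $\Phi$ annihilates $R_j$ for $j<k$, and $\Phi(f)=\lambda(f)p$ for $f\in R_k$;

(b) $\lambda$ is nonzero on $\operatorname{Sym}^kV$, and the image of $p$ in $\operatorname{Sym}^kE$ is nonzero;

(c) if $y\in W$ and $\lambda(f)\ne0$ for some $f\in K_y\cap R_k$, then $x\le_{LR}y$.

**Proposition 3.2.4.** *If $x$ and $y$ have test triples and $a(x)\ge a(y)$, then $x\le_{LR}y$.*

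*Proof.* Consider any test triple $(\Phi,\lambda,p)$, of degree $k$. The element $\Phi$ acts on $\operatorname{Sym}E$ and annihilates all degrees below $k$. Since $Q$ is invariant, $\Phi$ also annihilates $Q\operatorname{Sym}^{k-2}E$. By (a) and (b), the restriction of $\lambda$ to $\operatorname{Sym}^kV$ thus descends to a nonzero form on $\mathcal O_k$.

Furthermore, $\Phi(\operatorname{Sym}^kE)$ is the line spanned by the image of $p$, and this line lies in $H_k$ by (4). So $p$ has nonzero image in $\mathcal O_k$.

Apply the last observation to the triple for $y$. The image of $K_y\cap\operatorname{Sym}V$ in $\mathcal O$ is a $W$-stable homogeneous ideal that is nonzero in degree $a(y)$. By irreducibility it contains $\mathcal O_{a(y)}$, and hence it contains $\mathcal O_{a(x)}$. So the linear form in the triple for $x$ is nonzero on some element of $K_y\cap\operatorname{Sym}^{a(x)}V$, and (c) applies. ∎

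### 3.3 Longest elements

**Lemma 3.3.1.** *If $W_J$ is finite, then $w_J$ has a test triple.*

*Proof.* Here $k=\ell(w_J)$. Let $p$ be the product of the $k$ positive roots of $W_J$, and let $\Phi=\sum_{u\in W_J}(-1)^{\ell(u)}u$. Anti-invariant polynomials are divisible by $p$, so $\partial_J=p^{-1}\Phi$ is an $R^J$-linear map $R\to R^J$. Let $\lambda$ be its restriction to $R_k$. Then (a) holds. Condition (b) holds because $\lambda(p)=|W_J|$ and no root lies in the radical.

We check that $p\in K_{w_J}$. The ring $R$ is a Frobenius extension of $R^J$ with trace $\partial_J$ (see [5]). Let $\{f_i\}$ and $\{g_i\}$ be homogeneous dual bases. The element $\sum f_i\otimes g_i$ of $B=R\otimes_{R^J}R$ commutes with $R$, so it defines a bimodule map $R\to B$. Following this by the multiplication $B\to R$ and using (S4), we get $\sum f_ig_i\in K_{w_J}$.

For all $g\in R$ we have
$$pg=p\sum_i f_i\,\partial_J(g_ig)=\sum_{u\in W_J}(-1)^{\ell(u)}\Big(\sum_if_i\,u(g_i)\Big)u(g).$$
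Linear independence of automorphisms gives $\sum f_ig_i=p$, as required.

For (c), let $f\in K_y\cap R_k$. Consider the composite $B\to BB\to BB\to B$ given by
$$g\otimes g'\mapsto g\otimes1\otimes g'\mapsto g\otimes f\otimes g'\mapsto g\,\partial_J(f)\otimes g'.$$
It equals $\lambda(f)\,\mathrm{id}$, and it factors through an object of $\mathcal I_y$ by Lemma 3.2.1. If $\lambda(f)\ne0$, then $B_{w_J}\in\mathcal I_y$, which means that $w_J\le_{LR}y$. ∎

### 3.4 Proof of Theorem 3.1.1

In a direct product, both the cells and the set $W_c$ are products of the corresponding sets for the factors. So we may assume that $X$ is connected.

Suppose that $n(X)<m(X)$. Let $x\in W_c$ and let $w$ be a braid element. Theorem 2.2.1 gives
$$a(x)=n(x)\le n(X)<m(X)\le a(w).$$
Hence $x\not\le_{LR}w$, and $X$ is compatible by Proposition 2.1.2.

Suppose that $n(X)\ge m(X)$ and that $X$ is indefinite. Choose a commuting set $A$ of size $m(X)$ and a braid element $w$ of length $m(X)$. Then $a(w_A)=a(w)$, so $w_A\le_{LR}w$ by Lemma 3.3.1 and Proposition 3.2.4. Since $w_A\in W_c$, the graph $X$ is not compatible.

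Finally, suppose that $n(X)\ge m(X)$ and that $W$ is finite or affine. By [13, Corollary 3.1.3] and Shi's theorem [20], $W_c$ is a union of two-sided cells if and only if $X$ has no subgraph of type $D_4$, $\widetilde B_3$ or $\widetilde F_4$. The types $F_4$, $H_3$, $H_4$, $I_2(m)$ and $\widetilde G_2$ do not arise here, since they have $n(X)\le2$. The remaining types with no such subgraph are exactly $A_r$, $B_r$, $\widetilde A_r$ and $\widetilde C_r$. ∎

**Remark 3.4.1.** The first case replaces the computer verification for $F_4$, $H_3$ and $H_4$ in [13]. The theorem also settles infinite rank. By the basis theorem of [8], condition (ii) of Theorem 2.1.1 holds for an infinite graph if and only if it holds for every finite full subgraph.

### 3.5 Proof of Theorem 3.1.2

By Lemma 1.2.1 (iii) and Proposition 3.2.4, it remains to construct a test triple for an arbitrary $x\ne e$. (Lemma 3.3.1 covers $x=e$.) We need two published results. Call $\rho\in\mathfrak h^*$ or $\rho^\vee\in\mathfrak h$ *dominant* if it is strictly positive on all simple coroots or all simple roots, respectively.

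**Theorem 3.5.1 (Elias–Williamson [7]).** *Let $\rho$ be dominant and let $j\ge0$. The map $\widehat\rho^{\,j}$ induces an isomorphism from the sum of the summands $B_z(j)$ of $B_xB_y$ to the sum of the summands $B_z(-j)$, both regarded as subquotients of the perverse filtration.*

For $d\ne e$, let $B^!$ be the largest submodule, and $B^*$ the largest quotient, of $B_d$ on which the two actions of $R$ agree. They are free $R$-modules, generated in positive and negative degrees respectively. Given $\rho^\vee$, let $N^!$ and $N^*$ be their specializations along $R\to\mathbb R[\zeta]$, $f\mapsto f(\zeta\rho^\vee)$, where $\deg\zeta=2$.

**Theorem 3.5.2 (Williamson [25, Theorem 1.1]).** *Let $\rho^\vee$ be dominant. The natural map $N^!\to N^*$ is injective. If its cokernel is written as $G(1)$, then $\zeta^j:G^{-j}\to G^j$ is an isomorphism for all $j\ge0$.*

For $z\in W$, define an operator on $R$ by $\Phi_z(f)=\varepsilon_z\widehat f\eta_z(1)$.

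**Lemma 3.5.3.** *Each $\Phi_x$ is the action of an element of $\mathbb RW$.*

*Proof.* Let $s_1\cdots s_r$ be a reduced expression for some $w\le x$. Put $M=B_{s_1}\cdots B_{s_r}$ and $M'=B_{s_r}\cdots B_{s_1}$. Nesting the maps in (1) gives degree zero maps $\eta:R\to MM'$ and $\varepsilon:MM'\to R$ with
$$\varepsilon\widehat f\eta(1)=(1-s_1)\cdots(1-s_r)f.$$

Decompose $M$ and $M'$ into indecomposables. The map $\widehat f$ preserves each resulting summand $B_zB_{z'}(j)$ of $MM'$, and here $z\le w$. By Lemma 1.3.1, the components of $\eta$ and $\varepsilon$ on this summand can both be nonzero only if $j=0$ and $z'=z^{-1}$. In that case they are multiples of $\eta_z$ and $\varepsilon_z$. So $(1-s_1)\cdots(1-s_r)$ lies in the span of $\{\Phi_z:z\le x\}$.

Choose one reduced expression for each $w\le x$. The resulting operators are linearly independent, by triangularity and because $W$ acts faithfully on $R$. There are as many of them as there are elements $z\le x$. They therefore have the same span as the $\Phi_z$. ∎

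*Proof of Theorem 3.1.2.* Write the Gram matrix of the Tits form as $1-\Gamma$. The matrix $\Gamma$ is nonnegative and irreducible, and it has an eigenvalue greater than $1$. Let $(c_s)$ be its positive Perron–Frobenius eigenvector. Then
$$\rho=-\sum c_s\alpha_s\qquad\text{and}\qquad\rho^\vee=-\sum c_s\alpha_s^\vee$$
are dominant. Moreover $\rho\in V$, and $\rho^\vee$ vanishes on the radical of $V$.

Let $d=d(x)$ and $k=a(x)=\Delta(d)$, and take $\iota,\pi,\eta',\varepsilon'$ as in §1.3. Put $p=\varepsilon'\eta'(1)\in R_k$. Since $d\le_Rx$, we have $p\in K_x$.

For $f\in R_j$, the map $\pi\widehat f\iota$ is an endomorphism of $B_d$ of degree $2j-2k$. By (S2), it vanishes if $j<k$, and it is a scalar $\lambda(f)$ if $j=k$. We show that $(\Phi_x,\lambda,p)$ is a test triple.

Condition (a) follows from Lemma 3.5.3 and the formula $\Phi_x(f)=\varepsilon'\pi\widehat f\iota\eta'(1)$. If $f\in K_y\cap R_k$ and $\lambda(f)\ne0$, then $B_d\in\mathcal I_y$ by Lemma 3.2.1. Hence $x\sim_Rd\le_{LR}y$, which is (c).

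Since $B_d(k)$ and $B_d(-k)$ each occur once in $B_xB_{x^{-1}}$, Theorem 3.5.1 gives $\lambda(\rho^k)\ne0$. Thus $\lambda$ is nonzero on $\operatorname{Sym}^kV$. Also $p=\lambda(\rho^k)^{-1}\Phi_x(\rho^k)$ lies in $\operatorname{Sym}^kV$. To complete (b), it is enough to show that $p(\rho^\vee)\ne0$.

Choose homogeneous bases $\{\xi_i\}$ of $N^!$ and $\{\nu_i\}$ of $N^*$ such that $\xi_i$ maps to a power of $\zeta$ times $\nu_i$. The $i$th cyclic summand of $G$ is nonzero and occupies the degrees from $\deg\nu_i+1$ to $\deg\xi_i-1$. Theorem 3.5.2 therefore forces $\deg\nu_i=-\deg\xi_i$.

We have $B^!=\bigoplus_j\operatorname{Hom}(R,B_d(j))$. By (S3) and Lemma 1.2.1 (ii), exactly one $\xi_i$, say $\xi_1$, has degree $k$, and all the others have larger degree. The element $\eta'(1)$ belongs to a basis of $B^!$, so it specializes to a nonzero multiple of $\xi_1$.

Likewise, $\varepsilon'$ belongs to a basis of the dual of $B^*$, so it specializes to a nonzero form of degree $k$ on $N^*$. This form kills $\nu_i$ for $i>1$, because $\deg\nu_i<-k$. It is therefore nonzero on $\nu_1$. Since $\xi_1$ maps to $\zeta^k\nu_1$, we conclude that $p(\rho^\vee)\ne0$. ∎

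## 4. The projection property

Let $\mathcal L$ be the $\mathcal A^-$-span of $\{\widetilde t_w:w\in W_c\}$. For $w\in W_c$, the canonical basis element $c_w$ is the unique bar-invariant element of $\widetilde t_w+v^{-1}\mathcal L$ [11]. The *projection property* of [12] is the assertion that $\theta(C'_w)=c_w$ for all $w\in W_c$.

It holds for compatible graphs [12, 13], and so for all the graphs listed in Theorem 3.1.1. It also holds for star reducible groups [9]. It is referred to as conjectural in [9], and [10] records that no counterexample was known. We end by giving one.

**Proposition 4.1.** *Let $X$ be the complete bipartite graph with parts $A=\{s_1,\dots,s_r\}$ and $\{t,u\}$, with all labels equal to $3$. The element $y=w_A\,tu\,w_A$ is fully commutative. If $r=4$, then*
$$\theta(C'_y)=c_y-2c_{w_A}.$$
*If $r\ge5$, then $\theta(C'_y)\notin\mathcal L$.*

*Proof.* The only repeated letters in $y$ are the $s_i$, and the two copies of $s_i$ are separated by both $t$ and $u$. So $y\in W_c$, and the same holds for every element of $W_A\,tu\,W_A$.

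The interval $[e,y]$ is the union of the double cosets $W_AxW_A$ for $x\in\{e,t,u,tu\}$. For $x\ne e$, the element $x$ is minimal in its double coset and $A\cap xAx^{-1}=\emptyset$. So each element of that double coset is uniquely a reduced product $zxz'$ with $z,z'\in W_A$. Put $C=C'_{w_A}$. Since $w_Atw_A$ and $w_Auw_A$ have length $\ell(y)-1$, (K3) gives
$$C'_y=C\,\widetilde T_{tu}\,C+v^{-1}C(\widetilde T_t+\widetilde T_u)C+\widetilde P_{w_A,y}\,C .$$

Put $\delta=v+v^{-1}$ and $b_s=\theta(C'_s)=\widetilde t_s+v^{-1}$. Put $b=\theta(C)=b_{s_1}\cdots b_{s_r}$, which equals $c_{w_A}$. The relations $b_s^2=\delta b_s$ and $b_{s_1}b_tb_{s_1}=b_{s_1}$ give $bb_tb=\delta^{r-1}b$. Hence
$$b\,\widetilde t_t\,b=(\delta^{r-1}-v^{-1}\delta^r)b=-v^{-2}\delta^{r-1}b,$$
and the same holds with $u$ in place of $t$. Since $\theta(C\widetilde T_{tu}C)\in\widetilde t_y+v^{-1}\mathcal L$, we obtain
$$\theta(C'_y)\equiv c_y-2v^{-3}\delta^{r-1}c_{w_A}\pmod{v^{-1}\mathcal L}.$$

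If $r\ge5$, the right side does not lie in $\mathcal L$. If $r=4$, then $\theta(C'_y)-c_y+2c_{w_A}$ is a bar-invariant element of $v^{-1}\mathcal L$, so it is zero. ∎

## References

1. Y. Benoist and P. de la Harpe, Adhérence de Zariski des groupes de Coxeter, *Compos. Math.* 140 (2004).
2. X. Chen and H. Hu, Boundedness of Lusztig's $a$-function for Coxeter groups of finite rank, arXiv:2503.06432.
3. Y. de Cornulier, Semisimple Zariski closure of Coxeter groups, arXiv:1211.5635.
4. B. Elias, A diagrammatic Temperley–Lieb categorification, *Int. J. Math. Math. Sci.* (2010).
5. B. Elias, S. Makisumi, U. Thiel and G. Williamson, *Introduction to Soergel Bimodules*, Springer, 2020.
6. B. Elias and G. Williamson, The Hodge theory of Soergel bimodules, *Ann. of Math.* 180 (2014).
7. B. Elias and G. Williamson, Relative hard Lefschetz for Soergel bimodules, *J. Eur. Math. Soc.* 23 (2021).
8. J. J. Graham, *Modular representations of Hecke algebras and related algebras*, Ph.D. thesis, University of Sydney, 1995.
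9. R. M. Green, Star reducible Coxeter groups, *Glasg. Math. J.* 48 (2006).
10. R. M. Green, Generalized Jones traces and Kazhdan–Lusztig bases, *J. Pure Appl. Algebra* 211 (2007).
11. R. M. Green and J. Losonczy, Canonical bases for Hecke algebra quotients, *Math. Res. Lett.* 6 (1999).
12. R. M. Green and J. Losonczy, A projection property for Kazhdan–Lusztig bases, *Int. Math. Res. Not.* (2000).
13. R. M. Green and J. Losonczy, Fully commutative Kazhdan–Lusztig cells, *Ann. Inst. Fourier* 51 (2001).
14. R. M. Green and T. Xu, Kazhdan–Lusztig cells of $a$-value 2 in $a(2)$-finite Coxeter systems, *Algebr. Comb.* 6 (2023).
15. D. Kazhdan and G. Lusztig, Representations of Coxeter groups and Hecke algebras, *Invent. Math.* 53 (1979).
16. G. Lusztig, Cells in affine Weyl groups, I, *Adv. Stud. Pure Math.* 6 (1985); II, *J. Algebra* 109 (1987).
17. G. Lusztig, *Hecke Algebras with Unequal Parameters*, Amer. Math. Soc., 2003.
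18. I. G. Macdonald, Some irreducible representations of Weyl groups, *Bull. London Math. Soc.* 4 (1972).
19. V. Mazorchuk and V. Miemietz, Cell 2-representations of finitary 2-categories, *Compos. Math.* 147 (2011).
20. J.-Y. Shi, Fully commutative elements and Kazhdan–Lusztig cells in the finite and affine Coxeter groups, *Proc. Amer. Math. Soc.* 131 (2003).
21. J.-Y. Shi, Fully commutative elements and Kazhdan–Lusztig cells in the finite and affine Coxeter groups, II, *Proc. Amer. Math. Soc.* 133 (2005).
22. J.-Y. Shi, Fully commutative elements in the Weyl and affine Weyl groups, *J. Algebra* 284 (2005).
23. W. Soergel, Kazhdan–Lusztig-Polynome und unzerlegbare Bimoduln über Polynomringen, *J. Inst. Math. Jussieu* 6 (2007).
24. J. R. Stembridge, On the fully commutative elements of Coxeter groups, *J. Algebraic Combin.* 5 (1996).
25. G. Williamson, Local Hodge theory of Soergel bimodules, *Acta Math.* 217 (2016).
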